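\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\Fne}{\mathcal F_{\mathrm{ne}}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\epsilon}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\gr}{gr}
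\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\haru}{span}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Conj}{Conjecture}
\numberwithin{equation}{section}

\title[Simplicity of quantized reductions]{Quantized reductions and the simplicity of $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra or a basic classical Lie superalgebra, and let $f\in\g$ be an even nilpotent element. We prove that the quantized Drinfeld--Sokolov reduction of the simple affine vertex algebra $L_k(\g)$ with respect to $f$ is zero or simple, at every level $k$. This settles a conjecture of Kac, Roan and Wakimoto. An irreducibility criterion is given for the reductions of the other irreducible ordinary modules, and an example shows that these can be reducible. The ``$-$'' reduction of an irreducible module is shown to be zero or almost irreducible, for all $f$ and $k$.
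\end{abstract}
\maketitle

\section{Introduction}
The $\W$-algebra $\W^k(\g,f)$ is obtained from the universal affine vertex algebra $V^k(\g)$ by quantized Drinfeld--Sokolov reduction \cite{FF,KRW}. Most of what is known about its simple quotient $\W_k(\g,f)$ and its irreducible modules comes from reducing irreducible modules over the affine algebra $\hg$. One therefore needs to know when reduction preserves irreducibility.

For a principal nilpotent element of a simple Lie algebra, Frenkel, Kac and Wakimoto \cite{FKW} considered two reductions, $H_+^\bullet$ and $H_-^\bullet$. Arakawa \cite{A04} proved that each of them preserves the irreducibility of a highest weight module of non-critical level, under non-integrality conditions on the highest weight. He later treated $H_-^\bullet$ for all highest weights \cite{A07}, and Dhillon \cite{D} computed $H_+^\bullet$ for all dominant highest weights. For other nilpotent elements, Arakawa settled the minimal case, including superalgebras \cite{A05}, and the ``$-$'' reduction for good even gradings of Lie algebras \cite{A11}.

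The vertex algebra $\W^k(\g,f)=H^0_+(V^k(\g))$ itself is defined by the ``$+$'' reduction. Here the basic conjecture, due to Kac, Roan and Wakimoto \cite{KRW,KW08}, is that $H_+^0(L_k(\g))$ is zero or isomorphic to $\W_k(\g,f)$. Apart from the minimal case, it has been verified mainly at admissible levels (see \cite{AvE,ADFLM}), and it appears as a hypothesis in recent work such as \cite{SYZ}. In this paper we prove it in general.

\smallskip

We now state the results. Let $\g$ be a simple Lie algebra or a basic classical Lie superalgebra, let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be a good grading for an even nilpotent element $f\in\g_{-1}$, and let $k$ be any complex number. The critical level is allowed.

\begin{MainTh}[Theorem \ref{Th:vacuum}]\label{M1}
The vertex algebra $H^0_+(L_k(\g))$ is zero or simple. If it is nonzero, it is isomorphic to $\W_k(\g,f)$.
\end{MainTh}

This is a special case of a statement about modules. Let $\KL_k$ be the category of ordinary $\hg$-modules of level $k$. For a finite-dimensional irreducible $\g$-module $E$, let $L(E)\in\KL_k$ be the irreducible module with lowest component $E$. Let $\g^f$ be the centralizer of $f$, and put
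\[
\bar E=E/\g^f_{<0}E .
\]
We write $\Sing$ for the space of singular vectors of a $\W^k(\g,f)$-module.

\begin{MainTh}[Theorems \ref{Th:vanishing} and \ref{Th:plus}]\label{M2}
$ $
\begin{enumerate}
\item $H^q_+(M)=0$ for $q\ne0$ and all $M\in\KL_k$.
\item $\dim\Sing H^0_+(L(E))\le\dim\bar E$.
\item If $\bar E$ is irreducible over $\g^f_0$, then $H^0_+(L(E))$ is zero or irreducible.
\end{enumerate}
\end{MainTh}

For Lie algebras, part (1) is due to Arakawa \cite{A15}. For simply-laced $\g$ and irrational $k$, all $H^0_+(L(E))$ are irreducible \cite{CDN}. One might hope to remove the hypothesis of (3) at every level, but this is impossible: for $G_2$ at level $-2$, the subregular reduction of an irreducible ordinary module is reducible (Proposition \ref{Pro:G2}).

The same method applies to the ``$-$'' reduction. Its domain is a parabolic category $\cO_k^-$ of graded $\hg$-modules, defined in \S\ref{ss:minus}.

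\begin{MainTh}[Theorem \ref{Th:minus}]\label{M3}
We have $H_-^q(X)=0$ for $q\neq0$ and all $X\in\cO^-_k$. If $X$ is irreducible, then $H^0_-(X)$ is zero or almost irreducible; that is, it is generated by its lowest component and has no other singular vectors.
\end{MainTh}

The outline of the proof is that of \cite{A04}: an irreducible module is a quotient of an induced module and a submodule of its dual, and one studies the reductions of both. The difficulty is to control the singular vectors in the reduction of the dual of a Weyl module. We identify them with a Lie algebra cohomology group, whose dimension is bounded by the growth of a module over a finite-dimensional Lie superalgebra. Growth is unchanged by duality. So the bound can be computed on the Weyl module itself, where the PBW filtration is available.

Several of our tools have earlier forms. The relation between Whittaker modules and $\W$-modules is due to Skryabin \cite{Sk} for finite $\W$-algebras, and to Raskin \cite{R} and Dhillon--Raskin \cite{DR} for principal affine $\W$-algebras. Our filtrations are variants of the Kazhdan filtration \cite{GG}. The localization in \S\ref{ss:loc} is an algebraic form of Whittaker averaging, modeled on Arkhipov's twisting functors; compare \cite{R,D}. The link between Whittaker vectors and growth goes back to Kostant \cite{Ko} and Matumoto \cite{M}.

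\smallskip

Section 2 fixes notation. In Section 3 we compute the reductions of Whittaker modules and pass from other modules to Whittaker modules. Section 4 contains the growth estimate. The Main Theorems are proved in Section 5, which ends with the example and a conjecture.

\section{Preliminaries on the affine Lie superalgebra and the BRST complex}
Brackets, symmetric algebras $S$ and exterior algebras $\Lambda$ are taken in the super sense. Signs that come from the sign rule and play no role are written $\pm$. Isomorphisms may reverse parity, and $\dim$ is the total dimension.

\subsection{The affine Lie superalgebra $\hg$}
The even part $\g_{\bar0}$ is reductive; fix a Cartan subalgebra $\h$ of it. Fix an even non-degenerate invariant supersymmetric form $(\,|\,)$ on $\g$, and an automorphism $\omega$ of $\g$ that preserves the form and acts on $\h$ as $-1$. The grading $\g=\bigoplus\g_j$ is the eigenspace decomposition of $\ad x$ for an element $x\in\h$. That it is good for $f\in\g_{-1}$ means that $\g^f\subset\g_{\le0}$. Put $\n=\g_{>0}$.

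Let $\hg=\g[t,t^{-1}]\oplus\C K$, write $a(n)=a\otimes t^n$, and put $L\n=\n[t,t^{-1}]$. Unless stated otherwise, a \emph{module} is a smooth $\hg$-module of level $k$. Let $U=U(\hg)/(K-k)$.

Choose a basis of $\g$, homogeneous for the grading and the parity, that contains a basis of $\g^f$. Let $B$ be the resulting basis $\{a(n)\}$ of $\g[t,t^{-1}]$. Put $N=4\max\{j;\g_j\ne0\}+2$. For $y=a(n)$ with $a\in\g_j$, define
\[
\eps(y)=n+j,\qquad \nu(y)=\half-j-N\eps(y),\qquad
\chi(y)=\delta_{n,-1}(f|a),\qquad y^\chi=y+\chi(y).
\]
For homogeneous $y,y'$ we have:
\begin{equation}\label{eq:nu}
\begin{aligned}
&\text{the loop part of $[y,y']$ has $\nu$-degree $\nu(y)+\nu(y')-\half$;}\\
&\text{$\chi([y,y'])=0$ unless $\nu(y)+\nu(y')=0$;}\\
&\text{the central part of $[y,y']$ vanishes unless $\nu(y)+\nu(y')=1$.}
\end{aligned}
\end{equation}
The radical of the form $\chi([\,,\,])$ on $\g[t,t^{-1}]$ is $\g^f[t,t^{-1}]$.

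\subsection{The subalgebra $\fk$}
Decompose $\hg=\hg_-\oplus\fl\oplus\hg_+$ according to the sign of $\eps$, with $K\in\fl$. The subalgebra $\fl$ is finite-dimensional, and its even part is reductive. It is $\Z$-graded by $\ad x$. Put
\[
\m=\fl_{>0},\qquad \p=\fl_{\le0},\qquad \fk=\hg_+\oplus\m,\qquad \fu=L\n\cap\fk .
\]
By the choice of $N$, the function $\nu$ does not vanish on $B$, and $\fk$ is spanned by the $y\in B$ with $\nu(y)<0$. By \eqref{eq:nu}, $\chi$ is a character of $\fk$. We write $H^\bullet_\chi(\fk,X)$ and $H^\bullet_\chi(\m,X)$ for cohomology with respect to the twisted action $y\mapsto y^\chi$. Cochains of $\fk$ and $\hg_+$ are formed with restricted duals, so that $C^\bullet(\fk,X)=X\otimes\Lambda^\bullet(\fk^*)$. Put $\Wh(X)=H^0_\chi(\fk,X)$.

Let $y_1,\dots,y_r$ be the elements of $B\cap\fk$ that lie outside $\g[t]$, numbered so that $\nu(y_1)\le\dots\le\nu(y_r)$. They lie in $\g_{\ge1}[t^{-1}]t^{-1}$, and the last $\dim\m$ of them form a basis of $\m$. Put
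\[
\fk_i=(\fk\cap\g[t])+\haru(y_1,\dots,y_i),\qquad
\fu_i=\n[t]+\haru(y_1,\dots,y_i).
\]
Then $\fk_r=\fk$ and $\fu_r=\fu$. By \eqref{eq:nu}, $\fk_{i-1}$ is an ideal of $\fk_i$. Let $e_0$ be the number of even $y_i$ in $\m$, let $e_1$ be the number of even $y_i$ outside $\m$, and put $e=e_0+e_1$.

\subsection{The category $\KL_k$}
An object of $\KL_k$ is a graded module $M=\bigoplus_{s\ge0}M_s$, with $a(n)M_s\subset M_{s-n}$ and $\dim M_s<\infty$, on which $x$ acts semisimply. A vector of degree $s$ and $x$-weight $w$ is said to have \emph{energy} $s-w$. Thus $y\in B$ lowers energy by $\eps(y)$.

Write $\Ind$ for induction from $\g[t]\oplus\C K$ to $\hg$ at level $k$. For a finite-dimensional $\g$-module $E$ on which $x$ is semisimple, $V(E)=\Ind E$ is the Weyl module. If $E$ is irreducible, $L(E)$ denotes its irreducible graded quotient. In particular $V(\C)=V^k(\g)$ and $L(\C)=L_k(\g)$.

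Every $M\in\KL_k$ has the standard resolution
\begin{equation}\label{eq:res}
\cdots\to P_1\to P_0\to M\to0,\qquad
P_i=\Ind\bigl(\Lambda^i(\g[t,t^{-1}]/\g[t])\otimes M\bigr).
\end{equation}
The module $P_i$ belongs to $\KL_k$ and lives in degrees $\ge i$. It is an increasing union of submodules that have finite filtrations by Weyl modules.

Let $\hat\omega$ be the automorphism $a(n)\mapsto\omega(a)(-n)$, $K\mapsto-K$ of $\hg$. It preserves $\fl$ and exchanges $\hg_+$ with $\hg_-$. The graded dual of $M\in\KL_k$, twisted by $\hat\omega$, is denoted by $M^*$. This is an exact anti-equivalence of $\KL_k$ that preserves degrees and $\h$-weights. Since an irreducible $E$ is determined by its highest weight, there is an embedding
\begin{equation}\label{eq:embed}
L(E)\hookrightarrow V(E)^*.
\end{equation}

\subsection{The BRST complex}
For $y\in B\cap L\n$ let $\psi_y,\psi^y$ be the ghosts. They have the parity opposite to that of $y$ and cohomological degrees $-1$ and $1$, and their only nonzero brackets are $[\psi_y,\psi^y]=\pm1$. Let $\F_i$ be the Fock module generated by a vector $\vac_i$ of degree $0$ with
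\[
\psi_y\vac_i=0\quad(y\in\fu_i),\qquad \psi^y\vac_i=0\quad(y\notin\fu_i).
\]
The neutral generators $\Phi_y$, for $y\in\g_{1/2}[t,t^{-1}]$, satisfy $[\Phi_y,\Phi_{y'}]=\chi([y,y'])$. We set $\Phi_y=0$ for $y\in\g_{\ge1}[t,t^{-1}]$. Let $\Fne$ be their Fock module, whose vacuum is killed by $\Phi_y$ for $y\in\n[t]$.

The BRST differential of \cite{KRW} has the form
\begin{equation}\label{eq:d}
d=\sum_{y\in B\cap L\n}\pm(y^\chi+\Phi_y)\psi^y
+\sum_{y,y',y''}\pm\half c_{y,y'}^{y''}\,\psi^y\psi^{y'}\psi_{y''},
\end{equation}
where the $c_{y,y'}^{y''}$ are the structure constants of $L\n$. It is a mode of a field of the vertex algebra $V^k(\g)\otimes\Fne\otimes\F_0$. Hence it acts on $X\otimes\Fne\otimes\F$ for any module $X$ and any smooth module $\F$ over the ghosts. We have
\begin{equation}\label{eq:cartan}
[d,\psi_y]=\pm(y^\chi+\Phi_y+\rho(y)),
\end{equation}
where $\rho(y)$ is the ghost bilinear that gives the adjoint action of $y$. Define
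\[
H^\bullet_+(X)=H^\bullet(X\otimes\Fne\otimes\F_0),\qquad
H^\bullet_\fu(X)=H^\bullet(X\otimes\Fne\otimes\F_r).
\]
The first is the usual reduction, and the second is auxiliary. We let $\psi_y$ and $\Phi_y$ lower energy by $\eps(y)$, and $\psi^y$ raise it by $\eps(y)$. Then $d$ preserves energy.

\subsection{The $\W$-algebra}
Put $\W=\W^k(\g,f)=H^0_+(V^k(\g))$. It acts on the cohomology of each of the above complexes, functorially in $X$ and $\F$. Its unique simple graded quotient is $\W_k(\g,f)$.

For $b\in\g_{-j}$ with $j\ge0$, let $J^b(z)$ be the sum of $b(z)$ and the ghost bilinear given by the action of $b$ on $\g/\g_{\le0}\cong\n$. It has conformal weight $1+j$, and the neutral fields have conformal weight $\half$. We use the following results of Kac and Wakimoto \cite[\S\S2--4, Theorem 4.1]{KW04}.
\begin{itemize}
\item[(W1)] The modes of the $J^b$, the $\Phi_y$, the $\psi^y$ and the scalars span a Lie superalgebra. The vertex subalgebra $C^-$ generated by the corresponding fields is stable under $d$.
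\item[(W2)] $\W$ is strongly generated by classes of cocycles $W^a\in C^-$ of conformal weight $1+j$, where $a\in\g^f_{-j}$ runs over our basis of $\g^f$. The difference $W^a-J^a$ is a linear combination of normally ordered products of the $J^b$, the neutral fields and their derivatives. Each of these products has at least two factors or contains a derivative.
\end{itemize}
For $y=a(n)$ we write $W_y$ for the coefficient of $z^{-n-1}$ in $W^a(z)$, and we define $J_y$ in the same way. The operator $W_y$ lowers energy by $\eps(y)$. A vector of a $\W$-module is \emph{singular} if it is killed by all $W_y$ with $\eps(y)>0$. If energy is bounded below, every nonzero submodule contains a nonzero singular vector.

\section{Whittaker modules}

\subsection{Filtrations}
Let $\cN_i$ be the category of modules on which $y^\chi$ is locally nilpotent for every even $y\in B\cap\fk_i$. It is closed under subquotients and extensions, and $\KL_k\subset\cN_0$. The objects of $\cN_r$ are called \emph{Whittaker modules}.

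\begin{Lem}\label{Lem:nil}
Let $X\in\cN_i$ and $v\in X$. Then $U(\fk_i)v$ is finite-dimensional, and it is killed by all sufficiently long products of the $y^\chi$, $y\in\fk_i$. In particular, $\Wh(X)\ne0$ for every nonzero Whittaker module $X$.
\end{Lem}
\begin{proof}
All but finitely many elements of $B\cap\fk_i$ kill $v$. Placing these last in a PBW basis, we see that $U(\fk_i)v$ is finite-dimensional. The algebra $\fk_i$ acts on it through a finite-dimensional nilpotent quotient. For the twisted action, the weights of the even part vanish on a basis. So the even part acts by nilpotent operators, and Engel's theorem for superalgebras applies.
\end{proof}

For $p\in\half\Z$ let $F_pU$ be the span of the products $u_1^\chi\cdots u_s^\chi$, with $u_i\in B$ and $\sum\nu(u_i)\le p$. By \eqref{eq:nu},
\begin{equation}\label{eq:heis}
[y^\chi,y'^\chi]\equiv-\chi([y,y'])\pmod{F_{\nu(y)+\nu(y')-1/2}U}.
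\end{equation}
Hence $F_pU$ is already spanned by those products in which the factors from $\fk$ stand on the right.

An increasing exhaustive filtration $\{F_pX\}_{p\in\frac12\Z}$ of a module $X$ is \emph{admissible} if $F_pX=0$ for $p<0$ and $F_pU\cdot F_qX\subset F_{p+q}X$. We write $\bar y$ for the operator induced by $y^\chi$ on $\gr X$.

\begin{Lem}\label{Lem:filt}
Let $X$ be a Whittaker module.
\begin{enumerate}
\item The filtration $F_pX=\{v;\ F_{-p-1/2}U\cdot v=0\}$ is admissible. The common kernel in $\gr X$ of the $\bar y$, $y\in\fk$, is $F_0X=\Wh(X)$.
\item If a subspace $Z\subset\Wh(X)$ generates $X$, then $F_pX=F_pU\cdot Z$ is admissible.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Compatibility with $F_\bullet U$ is clear, and $F_pX=0$ for $p<0$ because $1\in F_0U$. In a product of degree $\le -p$ with the factors from $\fk$ on the right, these factors alone have degree $\le-p$. So the filtration is exhaustive by Lemma \ref{Lem:nil}, and $F_0X=\Wh(X)$.

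Let $p>0$, and let $v\in F_pX$ satisfy $y^\chi v\in F_{p+\nu(y)-1/2}X$ for all $y\in B\cap\fk$. The space $F_{-p}U$ is spanned by elements $uy^\chi$ with $y\in B\cap\fk$ and $u\in F_{-p-\nu(y)}U$. These kill $v$, so $v\in F_{p-1/2}X$.

(2) This follows from the same ordering of the factors.
\end{proof}

\subsection{The reductions of Whittaker modules}
Let $\fr$ be the span of the elements of $B$ outside $\g^f[t,t^{-1}]$. For an admissibly filtered $X$, put
\[
\Omega=\{v\in\gr X;\ \bar yv=0\text{ for }y\in\fr\cap\fk\}.
\]
By \eqref{eq:heis}, the $\bar y$ with $y\in\fr$ generate a non-degenerate Heisenberg superalgebra, and those with $y\in\g^f[t,t^{-1}]$ commute with it. The grading of $\gr X$ is bounded below. The Stone--von Neumann theorem therefore gives
\begin{equation}\label{eq:SvN}
\gr X\cong\Omega\otimes S(\fr_{\nu>0}).
\end{equation}

\begin{Pro}\label{Pro:gr}
Let $X$ be admissibly filtered. Then $H^q_\fu(X)=0$ for $q\ne0$. The space $H^0_\fu(X)$ has an exhaustive filtration, zero in negative degrees, with $\gr H^0_\fu(X)\cong\Omega$. The operator $W_y$ has filtration degree $\nu(y)$ and induces $\bar y$ on $\Omega$.
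\end{Pro}
\begin{proof}
Give $\psi_y$ and $\Phi_y$ the degree $\nu(y)$, and $\psi^y$ the degree $-\nu(y)$. All creation operators of $\Fne\otimes\F_r$ then have positive degree. So the tensor product filtration of $C=X\otimes\Fne\otimes\F_r$ is exhaustive and vanishes in negative degrees. The first sum in \eqref{eq:d} has degree $0$ and the second has degree $-\half$. Hence
\[
\gr d=\sum\pm z_y\psi^y,\qquad z_y=\bar y+\Phi_y .
\]

The $z_y$, $y\in L\n$, supercommute. They span their own orthogonal complement in the space spanned by the $\bar y$, $y\in\fr$, and the $\Phi_y$. Indeed, if $\bar u+\Phi_w$ commutes with all $z_y$, then $\chi([u-w,L\n])=0$, and this forces $u-w\in\g_{\ge1}[t,t^{-1}]$. It follows that $S(\fr_{\nu>0})\otimes\Fne$ is a polynomial superalgebra in the $z_y$ with $y\notin\fu$ and in further variables $\xi_y$ with $y\in\fu$, where $z_y=\partial/\partial\xi_y$ for $y\in\fu$. By \eqref{eq:SvN}, $\gr C$ is the tensor product of $\Omega$, the Koszul complex in $z_y,\psi_y$ $(y\notin\fu)$, and the de Rham complex in $\xi_y,\psi^y$ $(y\in\fu)$. Its cohomology is $\Omega$, in degree $0$. The spectral sequence converges and degenerates, which proves the first two assertions.

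The ghost part of $J_y$ has degree $\nu(y)-\half$, so $J_y$ has degree $\nu(y)$ and symbol $\bar y$. Thus a mode that lowers energy by $n$, of a field $J^b$ or a neutral field of conformal weight $\Delta$, has degree $\Delta-\half-Nn$. Consider a normally ordered product of $\ell$ such fields, with $s$ derivatives and total conformal weight $\Delta$. Its corresponding mode has degree at most $\Delta-s-\ell/2-Nn$. By (W2), $W_y-J_y$ has degree less than $\nu(y)$.
\end{proof}

\begin{Th}\label{Th:Whit}
Let $X$ be a Whittaker module.
\begin{enumerate}
\item $H^q_\fu(X)=0$ for $q\ne0$.
\item The map $v\mapsto v\otimes\vac$ is an isomorphism $\Wh(X)\cong\Sing H^0_\fu(X)$.
\item If $Z\subset\Wh(X)$ generates $X$, then it generates the $\W$-module $H^0_\fu(X)$.
\end{enumerate}
\end{Th}
\begin{proof}
Use the filtration of Lemma \ref{Lem:filt} (1). Proposition \ref{Pro:gr} gives (1), and shows that $F_0H^0_\fu(X)=\Wh(X)\otimes\vac$. These vectors are singular, because $\nu(y)<0$ when $\eps(y)>0$. Conversely, the symbol of a singular vector lies in $\Omega$ and is killed by $\g^f[t,t^{-1}]\cap\fk$. It is therefore killed by all of $\fk$, and so it has degree $0$. This proves (2).

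For (3), use the filtration of Lemma \ref{Lem:filt} (2). The image of $Z$ generates $\gr X$. By \eqref{eq:SvN} it generates $\Omega$ under the $\bar y$, $y\in\g^f[t,t^{-1}]$. Now apply Proposition \ref{Pro:gr} and induction on the filtration degree.
\end{proof}

\subsection{Localization}\label{ss:loc}
Let $y_l$ be even, and put $z=y_l^\chi$. Since $\ad z$ is locally nilpotent on $U$, we have the exact functor of Ore localization $X\mapsto X_z$. Explicitly,
\begin{equation}\label{eq:Ore}
u\,z^{-s}v=\sum_{p\ge0}\binom{s+p-1}{p}z^{-s-p}\bigl((\ad z)^pu\bigr)v\qquad(u\in U,\ v\in X).
\end{equation}
This formula shows that $X_z$ is smooth. Together with Lemma \ref{Lem:nil}, it also shows that localization preserves $\cN_{l-1}$, because $y_l$ normalizes $\fk_{l-1}$.

\begin{Lem}\label{Lem:acyclic}
If $z$ acts bijectively on $X$, then $H^\bullet_\fu(X)=0$ and $H^\bullet_\chi(\fk,X)=0$.
\end{Lem}
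\begin{proof}
By \eqref{eq:cartan}, the chain map $z+\rho(y_l)$ is homotopic to zero. The operator $\rho(y_l)$ commutes with $z$. It is locally nilpotent on $\F_r$, since it has negative $\nu$-degree. So $z+\rho(y_l)$ is bijective, and the complex is acyclic. The same argument applies to $X\otimes\Lambda(\fk^*)$.
\end{proof}

\begin{Pro}\label{Pro:Av}
Let $M\in\cN_i$, and let $m$ be the number of even $y_l$ with $l>i$. Suppose that $H^p_\chi(\fk,M)=0$ for $p<m$. Then $H^q_\fu(M)=0$ for $q\ne m$, and there is a Whittaker module $\Av M$ with
\[
H^m_\fu(M)\cong H^0_\fu(\Av M),\qquad
\Sing H^m_\fu(M)\cong\Wh(\Av M)\cong H^m_\chi(\fk,M).
\]
The module $\Av M$ is a quotient of the iterated localization of $M$ at these $m$ elements $y_l^\chi$.
\end{Pro}
\begin{proof}
Start with the complex $T=M$ in degree $0$. For $l=i+1,\dots,r$ in turn, leave $T$ unchanged if $y_l$ is odd, and replace $T$ by the total complex of $T\to T_z$, where $z=y_l^\chi$, if $y_l$ is even.

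After step $l$ the cohomology modules of $T$ lie in $\cN_l$. For odd $y_l$ this holds because $\cN_l=\cN_{l-1}$. For even $y_l$, the new cohomology modules are extensions of kernels and cokernels of maps $X\to X_z$ with $X\in\cN_{l-1}$. These kernels and cokernels lie in $\cN_{l-1}$, and $z$ is locally nilpotent on them.

The final complex $T$ lives in degrees $0,\dots,m$, has $T^0=M$, and its cohomology consists of Whittaker modules. Each term of positive degree is a direct sum of modules to which Lemma \ref{Lem:acyclic} applies. Hence the projection $T\to M$ induces isomorphisms on $H^\bullet_\fu$ and on $H^\bullet_\chi(\fk,\cdot)$. If $q$ is the least integer with $H^q(T)\ne0$, then
\[
H^q_\chi(\fk,M)\cong\Wh(H^q(T))\ne0 .
\]
So $H^q(T)=0$ for $q\neq m$. Put $\Av M=H^m(T)$, and apply Theorem \ref{Th:Whit}.
\end{proof}

\section{The cohomology of $\fk$}

\subsection{The category $\cP$}
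Let $\cP$ be the category of $\fl$-modules $Y$ of level $k$ on which $x$ is semisimple, with finite-dimensional eigenspaces $Y_w$ and with eigenvalues in a set of the form $c+\Z_{\ge0}$. The graded dual twisted by $\hat\omega$ defines a duality $Y\mapsto Y^*$ of $\cP$. It preserves the Hilbert series $h_Y(\tau)=\sum_w\dim Y_w\,\tau^{w-c}$.

Suppose that $Y\in\cP$ is finitely generated. Then $Y=U(\m)Y^0$ for a finite-dimensional $\p$-submodule $Y^0$. The PBW filtration $U_s(\m)Y^0$ is $\p$-stable, and $\gr Y$ is a finitely generated graded $S(\m)$-module. Moreover $Y$ has finite length, since it is finitely generated over the reductive Lie algebra $\fl_{\bar0}$ and locally finite over the parabolic subalgebra $\p_{\bar0}$.

For a finitely generated graded $S(\m)$-module $G$, put
\[
\mult G=\lim_{\tau\to1^-}\frac{h_G(\tau)}{h_{S(\m)}(\tau)}
=2^{-\dim\m_{\bar1}}\operatorname{rank}_{S(\m_{\bar0})}G .
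\]
Put $\mult Y=\mult\gr Y$. This number depends only on $h_Y$, and it is additive in short exact sequences. For an arbitrary $Y\in\cP$, define
\[
\rk Y=\sup\{\mult Z;\ Z\text{ is a subquotient of $Y$ of finite length}\}.
\]
Equivalently, the supremum may be taken over the finitely generated submodules of $Y$. The following properties are immediate.
\begin{itemize}
\item[(R1)] $\rk Y^*=\rk Y$.
\item[(R2)] The condition $\rk Y=0$ is preserved by subquotients, extensions and direct limits in $\cP$.
\item[(R3)] If $h_Y\le h_G$ coefficientwise, with $G$ as above, then $\rk Y\le\mult G$.
\end{itemize}
Let $\xi=-\chi|_\m$, regarded as a point of the affine superspace $\m^*$.

\begin{Lem}\label{Lem:finite}
For $Y\in\cP$ we have $H^i_\chi(\m,Y)=0$ if $i\ne e_0$, and
\[
\dim H^{e_0}_\chi(\m,Y)\le\rk Y .
\]
\end{Lem}
\begin{proof}
Cohomology commutes with direct limits, so we may assume that $Y$ is finitely generated.

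\textbf{Step 1.} We show that $\gr Y$ is free near $\xi$. The algebra $\p$ acts on $S(\m)=S(\fl/\p)$ by derivations, and compatibly on $\gr Y$. The value at $\xi$ of the vector field of $u\in\p$ is $y\mapsto-\chi([u,y])$. These values span the tangent space, because $\ad f$ is injective on $\g_{\ge1}$.

Localize at the maximal ideal $I$ of $\xi$, and choose minimal homogeneous generators $g_i$ of the localization of $\gr Y$. Suppose that there is a nontrivial relation $\sum s_ig_i=0$. Choose one for which the largest $b$ with all $s_i\in I^b$ is as small as possible. Then $b\ge1$. Some $u\in\p$ satisfies $us_i\notin I^b$ for some $i$. Applying $u$ gives a relation with coefficients congruent to the $us_i$ modulo $I^b$, which contradicts the choice of $b$.

So the localization is free, and its rank is $\mult Y$. Therefore $\Ext^i_{S(\m)}(\C_\xi,\gr Y)$ vanishes for $i\ne e_0$ and has dimension $\mult Y$ for $i=e_0$.

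\textbf{Step 2.} Let $C=Y\otimes\Lambda(\m^*)$ be the complex that computes $H^\bullet_\chi(\m,Y)$. Let $\bar C=\gr Y\otimes\Lambda(\m^*)$ be the Koszul complex that computes the Ext groups of Step 1. In both differentials, the term involving $\chi$ lowers the $x$-weight by one, and the other terms preserve it. So the parts $C_{\le D}$ and $\bar C_{\le D}$ of $x$-weight at most $D$ (in the coset of $\Z$ that occurs) are subcomplexes. They are finite-dimensional in each cohomological degree.

Filter $C_{\le D}$ by giving the degree $s-w-i$ to a cochain of PBW degree $s$, $x$-weight $w$ and cohomological degree $i$. The associated graded complex is $\bar C_{\le D}$. Hence $\dim H^i(C_{\le D})\le\dim H^i(\bar C_{\le D})$.

Next filter $\bar C/\bar C_{\le D}$ by $x$-weight. The cohomology of the associated graded complex is the part of $\Ext^\bullet_{S(\m)}(\C_0,\gr Y)$ of weight greater than $D$. Each of these Ext groups is finite-dimensional. So for fixed $i$ and large $D$ we have $H^i(\bar C_{\le D})=H^i(\bar C)$. Since $H^i(C)=\varinjlim H^i(C_{\le D})$, we obtain $\dim H^i(C)\le\dim H^i(\bar C)$.
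\end{proof}

\subsection{The homology of Weyl modules}
Let $M\in\KL_k$. The space of $p$-chains $M\otimes\Lambda^p(\hg_-)$ is bigraded by degree and $x$-weight. Its degrees are bounded below, and each degree has finite dimension. So each of its energy components belongs to $\cP$, and so does the component $H_p(\hg_-,M)_n$ of energy $n$. The complex $C^\bullet(\hg_+,M^*)$ is the bigraded dual of $C_\bullet(\hg_-,M)$. Hence
\begin{equation}\label{eq:dual}
H^p(\hg_+,M^*)_n\cong\bigl(H_p(\hg_-,M)_n\bigr)^*\quad\text{in }\cP .
\end{equation}

Define finite-dimensional nilpotent Lie superalgebras
\[
\fa=\hg_-\cap\g[t],\qquad \fs=\fa\cap\g^f[t].
\]
They act on $E$ by evaluation at $t=0$, and $H_0(\fs,E)=E/\g^f_{<0}E=\bar E$.

\begin{Pro}\label{Pro:key}
For every Weyl module $V(E)$ and every $p$,
\[
\sum_n\rk H_p(\hg_-,V(E))_n\le\dim H_{p-e_1}(\fs,E).
\]
\end{Pro}
\begin{proof}
\textbf{Step 1.} Filter $V(E)\otimes\Lambda(\hg_-)$ by the sum of the PBW degree in $V(E)$ and the number of exterior factors outside $\fa$. The associated graded complex is the chain complex of $\fa$ with coefficients in the Koszul complex
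\[
S(\g[t,t^{-1}]/\g[t])\otimes\Lambda(\hg_-/\fa)\otimes E .
\]
This Koszul complex is an $\fa$-equivariant resolution of $S(\fb)\otimes E$, where
\[
\fb=\g[t,t^{-1}]/(\g[t]+\hg_-).
\]
The space $\fb$ has the basis $y_1,\dots,y_r$. Write $\fb=\m\oplus\fb_+$, where $\fb_+$ is spanned by the $y_i$ with $\eps(y_i)>0$, and put
\[
Q_\bullet=C_\bullet(\fa,S(\fb)\otimes E).
\]
All bigraded pieces are finite-dimensional in each homological degree. So the Hilbert series of $H_p(\hg_-,V(E))_n$ is bounded coefficientwise by that of $H_p(Q)_n$.

\textbf{Step 2.} The algebra $\fa$ strictly lowers $\eps$, so it kills $\m\subset\fb$. Hence $Q$ is a complex of free $S(\m)$-modules. Each $(Q_p)_n$ has finite rank, because the elements of $\fb_+$ have strictly negative energy.

The rank of $H_p(Q)_n$ over $S(\m_{\bar0})$ is at most the dimension of the $p$-th homology of the fiber of $Q_n$ at $\xi|_{\m_{\bar0}}$, where $Q_n$ denotes the subcomplex of energy $n$. This fiber has a filtration with $2^{\dim\m_{\bar1}}$ subquotients, each isomorphic to $Q_n\otimes_{S(\m)}\C_\xi$. By (R3) we obtain
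\[
\sum_n\rk H_p(\hg_-,V(E))_n\le\dim H_p(\fa,A\otimes E),\qquad
A=S(\fb)\otimes_{S(\m)}\C_\xi .
\]

\textbf{Step 3.} We have $A\cong S(\fb_+)$, graded by $\eps$, and $\fa$ acts on it by derivations. For $u\in\fa$ and $y\in\fb_+$, the constant term of $u\cdot y$ is $-\chi([u,y])$. This pairing matches $\g_{-j}t^{s}$ with $\g_{j+1}t^{-s-1}$ for $0\le s<j$, and these subspaces exhaust $\fa$ and $\fb_+$. Since the grading is good, it induces a perfect pairing of $\fa/\fs$ with $\fb_+$.

Taking constant terms therefore defines an $\fa$-map from $A$ to the graded coinduced module $\Coind_\fs^\fa\C\subset\Hom_\fs(U(\fa),\C)$. It is injective: a polynomial whose lowest term has degree $b$ acquires a nonzero constant term under a suitable product of $b$ elements of $\fa$. It is bijective because the graded dimensions agree. Thus $A\otimes E\cong\Coind_\fs^\fa E$.

Choose a chain of graded subalgebras from $\fs$ to $\fa$, each an ideal of codimension one in the next. Let $\fs'\subset\fs''=\fs'+\C u$ be one step, and let $Z$ be a locally nilpotent graded $\fs'$-module. If $u$ is odd, coinduction agrees with induction, and $H_p(\fs'',\Coind Z)=H_p(\fs',Z)$. If $u$ is even, then $C_\bullet(\fs',\Coind Z)\cong C_\bullet(\fs',Z)\otimes\C[\zeta]$, with $u$ acting as $\partial/\partial\zeta$. In this case $H_p(\fs'',\Coind Z)=H_{p-1}(\fs',Z)$. The number of even steps is $\dim(\fb_+)_{\bar0}=e_1$. Hence $H_p(\fa,A\otimes E)\cong H_{p-e_1}(\fs,E)$.
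\end{proof}

\subsection{The cohomology of ordinary modules}
\begin{Th}\label{Th:coh}
$ $
\begin{enumerate}
\item $H^p_\chi(\fk,M)=0$ for $p<e$ and all $M\in\KL_k$.
\item $\dim H^e_\chi(\fk,V(E)^*)\le\dim\bar E$.
\end{enumerate}
\end{Th}
\begin{proof}
Let $M\in\KL_k$. By Lemma \ref{Lem:finite}, the Hochschild--Serre spectral sequence of the ideal $\hg_+\subset\fk$ has a single nonzero column. So
\[
H^{p+e_0}_\chi(\fk,M^*)\cong\bigoplus_nH^{e_0}_\chi(\m,H^p(\hg_+,M^*)_n).
\]
By Lemma \ref{Lem:finite}, \eqref{eq:dual} and (R1),
\[
\dim H^{p+e_0}_\chi(\fk,M^*)\le\sum_n\rk H_p(\hg_-,M)_n .
\]
Taking $M=V(E)$ and $p=e_1$, we obtain (2) from Proposition \ref{Pro:key}.

Now let $p<e_1$. The right-hand side vanishes for Weyl modules by Proposition \ref{Pro:key}, and hence for the modules $P_i$ of \eqref{eq:res} by (R2). The module $H_p(\hg_-,M)_n$ has a finite filtration by subquotients of the $H_{p-i}(\hg_-,P_i)_n$. So the right-hand side vanishes for all $M$. Every object of $\KL_k$ is of the form $M^*$, and (1) follows.
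\end{proof}

\section{Quantized reductions and irreducible representations}

\subsection{The functor $H^0_+$}
It remains to compare the Fock modules $\F_0$ and $\F_r$. For a Lie algebra they are isomorphic. For a superalgebra they are different ``pictures'' of the bosonic ghosts, and an argument is needed.

Let $P=\Ind Z$ be an induced module, with PBW filtration $\{P^{\le s}\}$. For any of the graded ghost modules $\F$ used below, filter $P\otimes\Fne\otimes\F$ by
\begin{equation}\label{eq:G}
G_s(P\otimes\Fne\otimes\F^q)=P^{\le s+q}\otimes\Fne\otimes\F^q .
\end{equation}
This filtration is exhaustive, and it is bounded below in each cohomological degree. We have $\gr P=S(\g[t^{-1}]t^{-1})\otimes Z$, and
\begin{equation}\label{eq:Koszul}
\gr d=\sum_{y\in B\cap\n[t^{-1}]t^{-1}}\pm\, y\,\psi^y ,
\end{equation}
where $y$ acts by multiplication.

\begin{Lem}\label{Lem:picture}
For induced modules $P$ there are isomorphisms of $\W$-modules $H^q_+(P)\cong H^{q+e}_\fu(P)$. They are natural with respect to all $\hg$-homomorphisms between induced modules.
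\end{Lem}
\begin{proof}
We compare $\F_{i-1}$ with $\F_i$. If $y_i$ is even, then $\vac_i\mapsto\psi_{y_i}\vac_{i-1}$ defines isomorphisms $\F_i^{q+1}\cong\F_{i-1}^q$.

If $y_i$ is odd, then $\gamma=\psi^{y_i}$ is a polynomial variable in $\F_i$. There is an exact sequence of modules over the ghosts
\[
0\to\F_i\to\F_i[\gamma^{-1}]\to\F_{i-1}\to0,
\]
in which $\gamma^{-1}\vac_i$, of degree $-1$, maps to $\vac_{i-1}$. The complex $P\otimes\Fne\otimes\F_i[\gamma^{-1}]$ is acyclic, because $\pm\gamma^{-1}\partial/\partial y_i$ is a contracting homotopy for \eqref{eq:Koszul}. So the connecting homomorphism identifies the cohomologies formed with $\F_{i-1}$ and with $\F_i$, with no shift of degree. The total shift is the number $e$ of even $y_i$.
\end{proof}

\begin{Th}\label{Th:vanishing}
Let $M\in\KL_k$. Then $H^q_+(M)=0$ for $q\ne0$, and
\[
\Sing H^0_+(M)\cong H^e_\chi(\fk,M).
\]
In particular, $H^0_+$ is exact on $\KL_k$.
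\end{Th}
\begin{proof}
By Theorem \ref{Th:coh} (1), Proposition \ref{Pro:Av} applies with $i=0$ and $m=e$. Thus $H^\bullet_\fu$ is concentrated in degree $e$ on $\KL_k$, the functor $H^e_\fu$ is exact, and $\Sing H^e_\fu(M)\cong H^e_\chi(\fk,M)$. It suffices to show that $H^q_+(M)\cong H^{q+e}_\fu(M)$.

Extend the degree on $M$ to $C(M)=M\otimes\Fne\otimes\F_0$ by giving $\psi_{a(n)}$, $\psi^{a(n)}$ and $\Phi_{a(n)}$ the degrees $-n$, $n$ and $-n-\half$. All degrees that occur are non-negative, and $d$ does not raise the degree. So the vectors of degree at most $D$ form a subcomplex $C(M)_{\le D}$, which is an exact functor of $M$. For the resolution \eqref{eq:res} we have $C(P_i)_{\le D}=0$ when $i>D$. Hence the total complex of $C(P_\bullet)_{\le D}$ is quasi-isomorphic to $C(M)_{\le D}$. Taking the union over $D$, we see that the total complex of $C(P_\bullet)$ computes $H^\bullet_+(M)$.

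Filter this total complex by the index $i$ of $P_i$. The filtration is exhaustive and bounded below. By Lemma \ref{Lem:picture}, $H^\bullet_+(P_i)$ is concentrated in degree $0$, and
\[
H^q_+(M)\cong H_{-q}(H^0_+(P_\bullet))\cong H_{-q}(H^e_\fu(P_\bullet)).
\]
Since $H^e_\fu$ is exact, this is $H^e_\fu(M)$ for $q=0$ and zero otherwise.
\end{proof}

\subsection{The images of Weyl modules}
Let $E$ be an irreducible finite-dimensional $\g$-module. Let $w$ be the largest eigenvalue of $x$ on $E$, and $E^{\rm top}$ its eigenspace. The following proposition adapts the argument of \cite{KW04} to Weyl modules.

\begin{Pro}\label{Pro:Weyl}
The lowest energy of $H^0_+(V(E))$ is $-w$, and the component of this energy is $E^{\rm top}\otimes\vac$. On it, $W_{a(0)}$ acts as $a$ for $a\in\g^f_0$. If $E=U(\g^f_{<0})E^{\rm top}$, then this component generates $H^0_+(V(E))$.
\end{Pro}
\begin{proof}
Let $C^-(E)\subset C(V(E))$ be the $C^-$-submodule generated by $E\otimes\vac$. By (W1) it is a subcomplex, and it is spanned by ordered monomials in creation modes applied to $E\otimes\vac$. The symbols of these monomials for the filtration \eqref{eq:G} form a basis of
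\begin{equation}\label{eq:Cminus}
S(\g_{\le0}[t^{-1}]t^{-1})\otimes E\otimes\Fne\otimes\Lambda(\n[t]^*).
\end{equation}
This space is the cohomology of \eqref{eq:Koszul}. So $C^-(E)$ computes $H^\bullet_+(V(E))$. It has no negative cohomological degrees, and hence $H^0_+(V(E))$ is the space of its $0$-cocycles.

All the generators in \eqref{eq:Cminus} have positive energy. So the energy components are finite-dimensional, and the lowest one is $E^{\rm top}\otimes\vac$. For $a\in\g^f_0$, the difference $W^a-J^a$ is quadratic in the neutral fields, and its zero mode kills $\vac$. This proves the first two assertions.

The map $\ad f$ induces isomorphisms $\g_{-j}/\g^f_{-j}\cong\g_{-j-1}\cong\g_{j+1}^*$ for $j\ge-\half$. Taking the Euler characteristic of \eqref{eq:Cminus} and using Theorem \ref{Th:vanishing}, we find that $H^0_+(V(E))$ has the same energy character as $S(\g^f[t^{-1}]t^{-1})\otimes E$.

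Suppose that $E$ has a basis of vectors $b_1\cdots b_lv$, with basis elements $b_i\in\g^f_{<0}$ and $v\in E^{\rm top}$. Consider the cocycles
\begin{equation}\label{eq:basis}
W_{a_1(-n_1)}\cdots W_{a_s(-n_s)}W_{b_1(0)}\cdots W_{b_l(0)}(v\otimes\vac),
\end{equation}
where $a_1(-n_1)\cdots a_s(-n_s)$ runs over the monomial basis of $S(\g^f[t^{-1}]t^{-1})$. Grade the complex by $x$-weight, with the neutral fields in weight $0$. By (W2), the component of $W^a$ of lowest $x$-weight is $J^a$ if $a\in\g^f_{<0}$, and it is all of $W^a$ if $a\in\g^f_0$. So the component of lowest $x$-weight of \eqref{eq:basis} has the symbol $a_1(-n_1)\cdots a_s(-n_s)\otimes b_1\cdots b_lv$ in \eqref{eq:Cminus}. These symbols are linearly independent, and therefore so are the vectors \eqref{eq:basis}. By the character computation they span $H^0_+(V(E))$.
\end{proof}

\subsection{The images of simple modules: the ``$+$'' reduction}
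\begin{Th}\label{Th:plus}
Let $E$ be an irreducible finite-dimensional $\g$-module. Then
\[
\dim\Sing H^0_+(L(E))\le\dim\bar E .
\]
If $\bar E$ is irreducible over $\g^f_0$, then $H^0_+(L(E))$ is zero or irreducible.
\end{Th}
\begin{proof}
By \eqref{eq:embed} and exactness, $H^0_+(L(E))$ is a submodule of $H^0_+(V(E)^*)$. The inequality follows from Theorems \ref{Th:vanishing} and \ref{Th:coh} (2).

Suppose that $\bar E$ is irreducible. The space $E^{\rm top}$ embeds in $\bar E$ as a $\g^f_0$-submodule. So $E^{\rm top}\cong\bar E$, and $E=U(\g^f_{<0})E^{\rm top}$. By exactness, $H^0_+(L(E))$ is a quotient of $H^0_+(V(E))$. By Proposition \ref{Pro:Weyl}, it is generated by the image of $E^{\rm top}$.

If $H^0_+(L(E))\ne0$, this image is isomorphic to the irreducible $\g^f_0$-module $\bar E$. It consists of singular vectors, so by the inequality it is all of $\Sing H^0_+(L(E))$. A nonzero submodule contains a nonzero singular vector. It therefore contains the whole image of $E^{\rm top}$, and it is the whole module.
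\end{proof}

For example, the hypothesis holds for the vector representation of $\mathfrak{sl}_n$, for every $f$ with its Dynkin grading. In that case $\bar E$ is spanned by the generators of the largest Jordan blocks of $f$.

\subsection{The simple vertex algebra}
\begin{Th}\label{Th:vacuum}
For every $k\in\C$, the vertex algebra $H^0_+(L_k(\g))$ is zero or simple. If it is nonzero, it is isomorphic to $\W_k(\g,f)$.
\end{Th}
\begin{proof}
By exactness, $H^0_+(L_k(\g))$ is a graded quotient of the vertex algebra $\W$. Its ideals are $\W$-submodules. Apply Theorem \ref{Th:plus} with $E=\C$.
\end{proof}

\begin{Rem}
Let $\g$ be a Lie algebra, and let $\mathcal S_f$ be the Slodowy slice. By \cite{A15}, the associated variety of $H^0_+(L_k(\g))$ is $X_{L_k(\g)}\cap\mathcal S_f$, and the reduction is nonzero exactly when $f\in X_{L_k(\g)}$. Theorem \ref{Th:vacuum} therefore gives $X_{\W_k(\g,f)}=X_{L_k(\g)}\cap\mathcal S_f$ whenever $f\in X_{L_k(\g)}$.
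\end{Rem}

\subsection{The images of simple modules: the ``$-$'' reduction}\label{ss:minus}
Let $\cO^-_k$ be the category of graded modules $X=\bigoplus_{n\in\frac12\Z_{\ge0}}X_n$ such that $yX_n\subset X_{n-\eps(y)}$ for $y\in B$, and each $X_n$ belongs to $\cP$. We call $n$ the energy, and we put
\[
H^q_-(X)=H^{q+e_0}_\fu(X).
\]
For a principal nilpotent element of a Lie algebra, this is the ``$-$'' reduction of \cite{FKW,A04}, transported by the element $w_0t_{-\bar\rho^\vee}$ of the extended affine Weyl group.

\begin{Th}\label{Th:minus}
Let $X\in\cO^-_k$. Then $H^q_-(X)=0$ for $q\ne0$. Suppose that $X$ is irreducible as a graded module, with $X_0\ne0$. Then
\[
\Sing H^0_-(X)=H^0_-(X)_0\cong H^{e_0}_\chi(\m,X_0),
\]
and this space generates $H^0_-(X)$.
\end{Th}
\begin{proof}
For $i=r-\dim\m$ we have $\fk_i=\hg_+$, so $X\in\cN_i$. The energy components of $H^p(\hg_+,X)$ belong to $\cP$. By Lemma \ref{Lem:finite} and the Hochschild--Serre spectral sequence,
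\[
H^p_\chi(\fk,X)=0\quad(p<e_0),\qquad
H^{e_0}_\chi(\fk,X)\cong H^{e_0}_\chi(\m,X^{\hg_+}).
\]
So Proposition \ref{Pro:Av} applies with $m=e_0$, and it gives the vanishing. The elements of $\m$ preserve energy. Hence $Y=\Av X$ is graded by non-negative energies, and the isomorphisms of that proposition are graded.

Let $X$ be irreducible. Then $X^{\hg_+}=X_0$, which gives the displayed formula. Since $X_0$ generates $X$, the component of energy $0$ generates each successive localization, because powers of $z^{-1}$ can be moved to the right as in \eqref{eq:Ore}. So $Y_0$ generates $Y$.

Let $Y'\subset Y$ be the submodule generated by $\Wh(Y)$. For a Whittaker module $Z$ graded by non-negative energies, Theorem \ref{Th:Whit} gives $\Wh(Z)_0=H^0_\fu(Z)_0$, and this is an exact functor of $Z$. Hence $\Wh(Y/Y')_0=0$. By Lemma \ref{Lem:nil} we get $(Y/Y')_0=0$, and so $Y'=Y$. Theorem \ref{Th:Whit} (3) completes the proof.
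\end{proof}

\begin{Rem}
It follows that $H^0_-(X)$ is irreducible exactly when its lowest component is irreducible over the Zhu algebra of $\W$. For a principal nilpotent element of a Lie algebra, this component has dimension at most $\rk X_0\le1$. So $H^0_-(X)$ is zero or irreducible, as in \cite{A04,A07}.
\end{Rem}

\subsection{A reducible example and a conjecture}
Let $\g$ be of type $G_2$, let $k=-2$, and let $f$ be subregular, with its Dynkin grading. Write $E_\mu$ for the irreducible $\g$-module of highest weight $\mu$. Number the fundamental weights so that $\dim E_{\varpi_1}=7$ and $\dim E_{\varpi_2}=14$. Then $\varpi_1(x)=1$ and $\varpi_2(x)=2$. We use two results of \cite{ADFLM}: $L(E_{\varpi_1})$ is a module over $L_{-2}(\g)$, and $H^0_+(L_{-2}(\g))\cong\C$.

\begin{Pro}\label{Pro:G2}
The $\W$-module $H^0_+(L(E_{\varpi_1}))$ is nonzero and reducible.
\end{Pro}
\begin{proof}
The algebra $\W$ acts through $H^0_+(L_{-2}(\g))\cong\C$. So it suffices to show that the dimension is at least $2$. By Proposition \ref{Pro:Weyl}, the component of $H^0_+(V(E_{\varpi_1}))$ of energy $-1$ is two-dimensional. Let $R$ be the maximal proper graded submodule of $V(E_{\varpi_1})$. We show that $H^0_+(R)$ has no component of energy $-1$.

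For $\mu=a\varpi_1+b\varpi_2$, the Sugawara weight of the lowest component of $V(E_\mu)$ is $\Delta_\mu=(\mu|\mu+2\rho)/4$. One computes $\Delta_{\varpi_1}=1$, $\Delta_{\varpi_2}=2$, and
\[
4(\Delta_\mu-\mu(x))=\tfrac23a(a-1)+2ab+2b(b-1).
\]
The right-hand side is positive unless $\mu\in\{0,\varpi_1,\varpi_2\}$.

The module $R$ is a union of submodules that have finite filtrations by quotients of Weyl modules $V(E_\mu)$. Each of these is generated in a degree $s\ge1$ such that $E_\mu\subset V(E_{\varpi_1})_s$ and $\Delta_\mu=1+s$. By Proposition \ref{Pro:Weyl} and exactness, it contributes only energies at least $s-\mu(x)=\Delta_\mu-\mu(x)-1$. The energy $-1$ would therefore require $\mu=\varpi_2$ and $s=1$. But $V(E_{\varpi_1})_1=\g\otimes E_{\varpi_1}$ has irreducible constituents of dimensions $7$, $27$ and $64$, so it does not contain $E_{\varpi_2}$.
\end{proof}

Thus Theorem \ref{Th:vacuum} does not extend to all irreducible objects of $\KL_k$. The module in this example is still completely reducible, which suggests the following statement. We have not proved it.

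\begin{Conj}
If $\g$ is a simple Lie algebra, then $H^0_+(L(E))$ is completely reducible for all $f$, $k$ and $E$.
\end{Conj}

\end{document}
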